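\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm,mathtools}
\usepackage{dsfont}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\kk}{\Bbbk}
\newcommand{\unit}{\mathds{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\tC}{\widetilde{\C}}
\newcommand{\ZZ}{\mathbb{Z}}
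\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\oQ}{\overline{\QQ}}
\newcommand{\oZ}{\overline{\ZZ}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\FP}{\mathrm{d}}
\newcommand{\Vect}{\mathrm{vect}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rJ}{\mathrm{J}}

\title[Cyclotomicity in positive characteristic]{Cyclotomicity and Cauchy's theorem for finite tensor categories in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\C$ be a finite tensor category over an algebraically closed field of
arbitrary characteristic $p$. We prove that the Frobenius--Perron dimensions of
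its objects are cyclotomic integers, and that the dimension of $\C$ generates a
Galois invariant ideal. If $\C$ is braided or semisimple, then every irreducible
representation of its Grothendieck ring is defined over a cyclotomic field. No
lifting to characteristic zero is used, so the results cover fusion categories
of global dimension zero. The proof realizes the Frobenius automorphism at a
prime $\ell\neq p$ through the rotation of $\ell$-th tensor powers.

For $p>0$ and $\C$ pivotal, we show that the Brauer lifts of the
Frobenius--Schur indicators of projective objects are $p$-adically continuous.
It follows that all dimensions lie in $\ZZ[\zeta_{Np^j}]$ for some $j$, where
$N$ is the order of the semisimple part of the twist of $\Z(\C)$, and that $N$
and the dimension of $\C$ have the same prime divisors apart from $p$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a finite tensor category $\C$ over an algebraically closed field $\kk$
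of characteristic $p\geq0$. The Frobenius--Perron dimensions $\FP(X)$ and
$\FP(\C)$ take the place of the degree of a representation and the order of a
finite group. They also take the place of degrees of field extensions. Shimizu
and Yadav \cite{SY26} recently established a Galois correspondence between the
subalgebras of a simple commutative algebra and the tensor subcategories of its
category of modules. It holds in every characteristic and without
semisimplicity, and it matches the degree $\FP(B_2)/\FP(B_1)$ of an extension of
closed subalgebras with the index of the corresponding subcategories. Unlike
their classical models, these numbers are only algebraic integers. The problem
is to decide which algebraic integers can occur.

For fusion categories in characteristic zero there are three basic
restrictions. First, the Grothendieck ring splits over a cyclotomic field, so
that dimensions are cyclotomic integers. This theorem of
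Etingof--Nikshych--Ostrik \cite[Theorem~8.51 and Corollary~8.53]{ENO05} builds
on \cite{dBG91,CG94}. Second, Ostrik \cite{Ost09} proved that $\FP(\C)$ and the
other formal codegrees are \emph{$d$-numbers}, that is, they generate Galois
invariant ideals. Third, a spherical fusion category satisfies Cauchy's theorem:
its global dimension and its Frobenius--Schur exponent have the same prime
divisors \cite{KSZ06,NS07b,BNRW16}. These results are among the main
obstructions to categorification \cite{AY09,CMS11,LPR20}, and the third one
underlies rank-finiteness for modular categories.

For general fusion categories, their proofs rest on the $S$-matrix of the
Drinfeld center. When $p>0$, this matrix has entries in $\kk$ and detects the
Grothendieck ring only modulo $p$. A fusion category of non-zero global
dimension can be lifted to characteristic zero \cite[\S9]{ENO05}, but this
excludes the categories which are special to characteristic $p$. For instance,
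the categories $\mathrm{Ver}_{p^n}$ of \cite{BEO23} contain objects of dimension
$2\cos(\pi/p^n)$, although $\kk$ has no root of unity of order $p$. For
symmetric categories one has Adams operations, and now also the fiber functors
to $\mathrm{Ver}_{p^n}$ of the preprint \cite{OAI26}. Outside of these classes,
cyclotomicity in positive characteristic was, to our knowledge, open even for
fusion categories. Compare \cite[Questions~5.2 and~5.3]{LPR20}, which ask
whether fusion rings ruled out over the complex numbers can be categorified
when $p>0$.

In this paper we prove analogues of all three restrictions in positive
characteristic. We do not assume semisimplicity, and we use neither an
$S$-matrix nor a lifting of the category.

\subsection*{Cyclotomicity and its consequences}
The main result is Theorem~\ref{thm:main}. Our concern is the case $p>0$, but
the proof does not depend on the characteristic. For every finite tensor
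category $\C$, it states the following.
\begin{enumerate}
  \item The number $\FP(X)$ is a cyclotomic integer for every $X\in\C$, and
  $\FP(\C)$ is a cyclotomic $d$-number.
  \item If $\C$ is braided or semisimple, then every irreducible representation
  of the Grothendieck ring of $\C$ is defined over a cyclotomic field.
  \item If $\C$ is semisimple, then its formal codegrees are cyclotomic
  $d$-numbers.
\end{enumerate}
Thus a fusion ring which fails the cyclotomic test or the $d$-number test has no
categorification in any characteristic. It also follows that the gap above $2$
found by Calegari--Morrison--Snyder \cite{CMS11} persists in all finite tensor
categories, and that the degrees in the Galois correspondence of \cite{SY26} are
cyclotomic $d$-numbers.

These statements come from one formula. Suppose that $\C$ is pivotal and fix
$Z\in\Z(\C)$. The space $\Hom_\C(Z,X^{\otimes m})$ carries the rotation operator
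of Ng and Schauenburg \cite{NS10}. For a prime $\ell$, we lift the
$\ell$-primary parts of the eigenvalues of the $\ell$-th rotation to $\oQ$ and
denote their sum by $\omega^Z_\ell(X)$. Set $h_Z(X)=\dim\Hom_\C(Z,X)$. If $e$ is
an idempotent in the split Grothendieck algebra of $\C$ over $\oQ$, then
\begin{equation}\label{eq:intro}
  \omega^Z_\ell(e)=\mathrm{Frob}_\lambda^{-1}\bigl(h_Z(e)\bigr)
\end{equation}
for almost all $\ell$ and every prime $\lambda$ above $\ell$
(Theorem~\ref{thm:idempotent}). The left-hand side does not involve $\lambda$.
By Chebotarev's theorem, $h_Z(e)$ therefore lies in an abelian extension of
$\QQ$.

The proof of \eqref{eq:intro} combines two classical ideas. Since $\C$ is
defined over a finitely generated field, the eigenvalues of the rotation of
$X^{\otimes\ell^j}$ which have large order come in large Galois orbits. This is
the mechanism of Grothendieck's $\ell$-adic monodromy theorem
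\cite[Appendix]{ST68}, and here it produces congruences modulo growing powers of
$\ell$. We transfer these congruences to idempotents by the method of Zalesskii,
Bass and Cliff for group rings \cite{Zal72,Bas76,Cli80}. The final use of
Chebotarev's theorem is also familiar from the theory of $\Lambda$-rings
\cite{BdS08}.

\subsection*{Cauchy's theorem}
Now let $p>0$ and let $\C$ be pivotal. Write $N$ for the least common multiple
of the orders of the twists of the simple objects of $\Z(\C)$. In
Theorem~\ref{thm:cauchy}, we prove that the dimensions of all objects lie in
$\ZZ[\zeta_{Np^j}]$ for some $j$, and that
\[
  \ell\mid N
  \quad\Longleftrightarrow\quad
  \ell\mid\mathrm{Norm}\bigl(\FP(\C)\bigr)
  \qquad\text{for every prime }\ell\neq p.
\]
In particular, the dimension and the exponent of a finite-dimensional pivotal
Hopf algebra over $\kk$ have the same prime divisors apart from $p$.

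Formula \eqref{eq:intro} says nothing about the finitely many primes which
matter here. To reach them, we prove that the Brauer trace of the $m$-th
rotation of a projective object is a continuous function of
$m\in\ZZ/N\times\ZZ_p$. A small prime can then be approximated by large ones.
This continuity replaces the periodicity of Frobenius--Schur indicators.

\subsection*{Organization}
Section~\ref{sec:prelim} collects what we need about dimensions, twists and
traces. In Section~\ref{sec:rotation}, we study rotations and prove the
congruences. Section~\ref{sec:cyclotomic} contains the proof of
\eqref{eq:intro}, the cyclotomicity theorem, its consequences and two examples.
Section~\ref{sec:cauchy} treats $p$-adic continuity and Cauchy's theorem, and
records two questions that we leave open.


\section{Preliminaries}\label{sec:prelim}
Throughout, $\kk$ is algebraically closed of characteristic $p\geq0$, and
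$\Vect$ is the category of finite-dimensional vector spaces over $\kk$. The
letter $\ell$ always denotes a prime different from $p$. We suppress
associativity and unit constraints and abbreviate $X^{\otimes m}$ to $X^m$.

\subsection{Algebraic numbers}
Let $\oZ\subset\oQ\subset\mathbb{C}$ be the ring of algebraic integers. A number
is \emph{cyclotomic} if it lies in $\QQ(\zeta_n)$ for some $n$. By the
Kronecker--Weber theorem, this holds for every element of an abelian extension
of $\QQ$. A non-zero $t\in\oZ$ is a \emph{$d$-number} if $t/\gamma(t)$ is a unit
of $\oZ$ for all $\gamma\in\Gal(\oQ/\QQ)$. It is enough that these quotients lie
in $\oZ$, since they have norm $1$.

Let $\mu(\kk)$ be the group of roots of unity in $\kk$, and let $\alpha_\ell$
denote the $\ell$-primary component of $\alpha\in\mu(\kk)$. We fix an injective
homomorphism
\[
  \iota:\mu(\kk)\longrightarrow\oQ^\times .
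\]
If $p>0$, we choose it as follows. Let $W$ be the ring of Witt vectors of $\kk$.
We embed $\oQ$ in an algebraic closure of the fraction field of $W$, which gives
$\oQ$ a $p$-adic topology, and we take $\iota(\alpha)$ to be the Teichm\"uller
representative $[\alpha]\in W$.

\subsection{Finite tensor categories}
Our reference is \cite{EGNO15}. In particular, the dual $X^*$ comes with
$\ev_X:X^*\otimes X\to\unit$ and $\coev_X:\unit\to X\otimes X^*$. For a finite
tensor category $\C$, we denote the simple objects by $L_i$ and their projective
covers by $P_i$.

We use two rings. The Grothendieck ring $\Gr(\C)$ has the simple objects as a
basis. The split Grothendieck ring $a(\C)$ has the indecomposable objects as a
basis, and the $P_i$ span an ideal $K_0(\C)$ of it. For $V\in\C$, the function
\[
  h_V(X)=\dim_\kk\Hom_\C(V,X)
\]
is additive on $a(\C)$. It descends to $\Gr(\C)$ if $V$ is projective. Additive
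functions are always extended linearly when the scalars are extended.

The regular element $R=\sum_i\FP(L_i)[P_i]\in K_0(\C)\otimes\oZ$ satisfies
$[X]R=R[X]=\FP(X)R$ and $\FP(R)=\FP(\C)$ \cite[\S6.1]{EGNO15}. Exactly one $P_i$
has socle $\unit$, and its top is invertible \cite[\S6.4]{EGNO15}. Hence
$h_\unit(R)=1$. Since $h_V(R)=h_\unit(R[V^*])$, we obtain
\begin{equation}\label{eq:regular}
  R^2=\FP(\C)R,\qquad h_V(R)=\FP(V).
\end{equation}

An object of the Drinfeld center $\Z(\C)$ is an object $Z\in\C$ with a
half-braiding $\sigma_X:Z\otimes X\to X\otimes Z$. The forgetful functor has a
right adjoint $\rI$, and \cite[Lemma~6.2.4 and Theorem~7.16.6]{EGNO15} give
\begin{equation}\label{eq:center}
  \FP(\Z(\C))=\FP(\C)^2,\qquad \FP(\rI(X))=\FP(\C)\,\FP(X).
\end{equation}

\subsection{Pivotal categories and twists}
Suppose that $\C$ is pivotal. We may assume that the pivotal structure is strict
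\cite[Theorem~2.2]{NS07a}, so that $X^{**}=X$. The braided category $\Z(\C)$ is
pivotal as well, and it has a right and a left twist:
\begin{align*}
  \theta_Z&=(\id_Z\otimes\ev_{Z^*})(\sigma_Z\otimes\id_{Z^*})(\id_Z\otimes\coev_Z),\\
  \theta'_Z&=(\ev_Z\otimes\id_Z)(\id_{Z^*}\otimes\sigma_Z)(\coev_{Z^*}\otimes\id_Z).
\end{align*}
They are natural automorphisms, related by $\theta'_Z=(\theta_{Z^*})^*$. If $c$
denotes the braiding, then
$\theta_{X\otimes Y}=(\theta_X\otimes\theta_Y)c_{Y,X}c_{X,Y}$. The inverse of
$\theta$ is the Drinfeld morphism:
\begin{equation}\label{eq:drinfeld}
  \theta_Z^{-1}=(\ev_Z\otimes\id_Z)(\sigma_{Z^*}\otimes\id_Z)(\id_Z\otimes\coev_{Z^*}).
\end{equation}

The next lemma is Etingof's form of Vafa's theorem \cite[Theorem~4.1]{Eti02}. As
that paper works over $\mathbb{C}$, we recall the argument.

\begin{lemma}\label{lem:vafa}
The scalar $\theta_Z$ is a root of unity for every simple $Z\in\Z(\C)$.
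\end{lemma}
\begin{proof}
We work in $\B=\Z(\C)$, and $L_i$, $P_i$ and $R$ refer to $\B$. For an
automorphism $a$ of $V\in\B$, set
\[
  \Det(a)=\sum_i\FP(L_i)\otimes\det\bigl(a|\Hom(P_i,V)\bigr)\in\RR\otimes_\ZZ\kk^\times .
\]
This is additive under composition and in short exact sequences. Using an
$a$-stable composition series, one gets
$\Det(a\otimes\id_X)=\Det(\id_X\otimes a)=\FP(X)\Det(a)$.

Let $f$ be an additive function from $\Gr(\B)$ to a real vector space such that
\[
  f(X\otimes X')=\FP(X')f(X)+\FP(X)f(X').
\]
Taking $X'=R$ gives $\FP(\B)f(X)=0$, so $f=0$. By the hexagon axioms, this
applies to $f(X)=\Det(c_{Y,X}c_{X,Y})$ for each $Y$. Consequently it applies to
$f(X)=\Det(\theta_X)$. For simple $Z$ we find $\FP(Z)\otimes\theta_Z=0$, which
means that $\theta_Z$ has finite order.
\end{proof}

We write $N=N(\C)$ for the least common multiple of the orders of these roots of
unity. If $p>0$, it is prime to $p$. By naturality, $\theta_Z^N$ and
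$(\theta'_Z)^N$ are unipotent for every $Z\in\Z(\C)$.

\subsection{The pivotal cover}
We remove the assumption of pivotality by means of the double cover of
\cite[Remark~3.1]{ENO05}; see also \cite{Shi15}.

\begin{lemma}\label{lem:cover}
Suppose that $\C$ is braided or semisimple. Then there are a pivotal finite
tensor category $\tC$ and a tensor functor $U:\tC\to\C$ with an exact two-sided
adjoint $\rJ$ such that
\[
  U\rJ(X)\cong X\oplus X,\qquad
  \rJ(X)\otimes\rJ(Y)\cong\rJ(X\otimes Y)^{\oplus2}.
\]
If $\C$ is braided, then so is $\tC$.
\end{lemma}
\begin{proof}
By \cite[Theorem~3.3]{ENO04}, the tensor functor $(-)^{****}$ is isomorphic to
conjugation by an invertible object, which is $\unit$ if $\C$ is semisimple. If
$\C$ is braided, then the braiding trivializes this conjugation. In both cases
we have a monoidal isomorphism $\delta:\id\to(-)^{****}$. Being monoidal, it
satisfies $\delta_{X^{**}}=\delta_X^{**}$. Thus $(-)^{**}$ and $\delta$ define
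an action of $\ZZ/2$ on $\C$.

Let $\tC$ be the equivariantization. Its objects are the pairs $(X,a)$, where
$a:X\to X^{**}$ is an isomorphism with $a^{**}a=\delta_X$. The morphisms $a$
form a pivotal structure on $\tC$, and a braiding of $\C$ is inherited by $\tC$.
Induction $\rJ$ is a two-sided adjoint of the forgetful functor $U$, and it
takes a projective generator to a projective generator. Hence $\tC$ is finite,
also when $p=2$. We have $U\rJ(X)=X\oplus X^{**}$, and $X^{**}\cong X$ in both
of our cases. The last isomorphism in the statement follows from the projection
formula $\rJ(X)\otimes V\cong\rJ(X\otimes U(V))$.
\end{proof}

\subsection{Traces of prime powers}
Fix a prime $q$ and a finite alphabet. A word is \emph{aperiodic} if it is not a
power of a shorter word. Let $\cL_i$ be a set of representatives, up to cyclic
rotation, of the aperiodic words of length $q^i$. The following lemma is
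standard; compare \cite{Cli80}.

\begin{lemma}\label{lem:necklace}
Let $\Lambda$ be a ring, $M$ an abelian group, and $f:\Lambda\to M$ an additive
map with $f(xy)=f(yx)$.
\begin{enumerate}
  \item For $x_1,\dots,x_r\in\Lambda$, we have
  \[
    f\bigl((x_1+\dots+x_r)^{q^j}\bigr)
    =\sum_{i=0}^jq^i\sum_{w\in\cL_i}f\bigl(w(x_1,\dots,x_r)^{q^{j-i}}\bigr).
  \]
  \item If $x\equiv y\pmod{q\Lambda}$, then
  $f(x^{q^j})\equiv f(y^{q^j})\pmod{q^{j+1}M}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A word of length $q^j$ is a power of a unique aperiodic word. If the latter has
length $q^i$, then there are $q^i$ rotations, on which $f$ takes the same value.
This proves (1). For (2), apply (1) to $x=y+qz$. Every word other than the
letter $y$ contains the letter $qz$. Its contribution is therefore divisible by
$q^{i+q^{j-i}}$, and $i+q^{j-i}\geq j+1$.
\end{proof}


\section{Rotations of tensor powers}\label{sec:rotation}
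In this section, $\C$ is a pivotal finite tensor category, $N=N(\C)$, and $Z$ is
an object of $\Z(\C)$.

\subsection{The construction \texorpdfstring{$\rho$}{rho}}
Following \cite[\S2]{NS10}, define
$\tau_{X,Y}:\Hom_\C(Z,X\otimes Y)\to\Hom_\C(Z,Y\otimes X)$ by
\begin{equation}\label{eq:tau}
  \tau_{X,Y}(f)=(\ev_X\otimes\id_{Y\otimes X})(\id_{X^*}\otimes f\otimes\id_X)
  (\sigma_{X^*}\otimes\id_X)(\id_Z\otimes\coev_{X^*}).
\end{equation}
This is natural in $X$ and $Y$, and it satisfies
\begin{equation}\label{eq:coherence}
  \tau_{X\otimes Y,V}=\tau_{Y,V\otimes X}\circ\tau_{X,Y\otimes V},
  \qquad
  \tau_{X,\unit}(f)=f\circ\theta_Z^{-1}.
\end{equation}
The first equality expresses the multiplicativity of $\sigma$, $\ev$ and
$\coev$. By naturality, the second one reduces to $f=\id_Z$, where it is
\eqref{eq:drinfeld}.

For $m\geq1$, the \emph{rotation} of $\Hom_\C(Z,X^m)$ is
$\rho_m(X)=\tau_{X,X^{m-1}}$. From \eqref{eq:coherence} we get
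\begin{equation}\label{eq:powers}
  \rho_{mn}(X)^n=\rho_m(X^n),\qquad \rho_m(X)^m(f)=f\circ\theta_Z^{-1}.
\end{equation}
In particular, every eigenvalue $\alpha$ of $\rho_m(X)$ satisfies
$\alpha^{mN}=1$.

\begin{lemma}\label{lem:descent}
Given $X_1,\dots,X_r\in\C$, there is a finitely generated subfield
$\kk_0\subseteq\kk$ with the following property. For every tensor product $X$ of
copies of the $X_i$ and every $m$, the characteristic polynomial of $\rho_m(X)$
has coefficients in $\kk_0$.
\end{lemma}
\begin{proof}
Identify $\C$ with the category of finite-dimensional modules over a
finite-dimensional algebra $A$. By the Eilenberg--Watts theorem, the tensor
product is given by a finite-dimensional $(A,A\otimes_\kk A)$-bimodule, and its
constraints are given by isomorphisms of finite-dimensional bimodules. Add to
these data the modules $\unit$, $Z$, $X_i$, $X_i^*$ and the morphisms
$\ev_{X_i}$, $\coev_{X_i^*}$, $\sigma_{X_i^*}$. All of this is described by
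finitely many matrices, so it is defined over a finitely generated field
$\kk_0$.

We obtain a monoidal category $\C_0$ over $\kk_0$. Extension of scalars is a
monoidal functor $\C_0\to\C$ which commutes with the formation of Hom spaces. By
\eqref{eq:tau}, the map $\tau_{X_i,Y}$ is defined over $\kk_0$ whenever $Y$
comes from $\C_0$. By \eqref{eq:coherence}, $\rho_m(X)$ is a composite of such
maps.
\end{proof}

\subsection{The indicators}
The trace of $\rho_m(X)$ is a generalized Frobenius--Schur indicator. It lies in
$\kk$, and we need two substitutes with values in $\oZ$.

\begin{definition}
We set
\[
  \nu^Z_m(X)=\sum_{\alpha}\iota(\alpha),
  \qquad
  \omega^Z_\ell(X)=\sum_{\alpha}\iota(\alpha_\ell).
\]
The first sum runs over the eigenvalues of $\rho_m(X)$ and the second over those
of $\rho_\ell(X)$, counted with algebraic multiplicity.
\end{definition}

The numbers $\nu^Z_m(X)$ will not be used before Section~\ref{sec:cauchy}.

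\begin{lemma}\label{lem:additive}
Suppose that $\ell\nmid N$. Then $\omega^Z_\ell$ defines an additive map
$a(\C)\to\ZZ[\zeta_\ell]$, which descends to $\Gr(\C)$ if $Z$ is projective in
$\C$. Both $f=h_Z$ and $f=\omega^Z_\ell$ satisfy $f(xy)=f(yx)$.
\end{lemma}
\begin{proof}
The values lie in $\ZZ[\zeta_\ell]$ because $\alpha^{\ell N}=1$. The space
$\Hom_\C(Z,(X\oplus Y)^\ell)$ is a direct sum indexed by the words of length
$\ell$ in $X$ and $Y$, and the rotation permutes the summands cyclically. The
two constant words contribute $\omega^Z_\ell(X)+\omega^Z_\ell(Y)$. Every other
orbit has length $\ell$. On such an orbit, the rotation is conjugate to its
multiple by a primitive $\ell$-th root of unity $\xi\in\kk$. The contribution of
the orbit is thus unchanged under multiplication by $\iota(\xi)\neq1$, so it is
zero.

Next, let $Z$ be projective in $\C$, and let $0\to X'\to X\to X''\to0$ be exact.
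Filter $X^\ell$ by letting the $i$-th term be the sum of the words in $X'$ and
$X$ with $i$ letters $X'$. The associated graded object is
$(X'\oplus X'')^\ell$. Apply the exact functor $\Hom_\C(Z,-)$. By naturality of
$\tau$, the operator $\rho_\ell(X)$ preserves the resulting filtration and
induces $\rho_\ell(X'\oplus X'')$ on the associated graded space. Hence these
two operators have the same eigenvalues.

Finally, $\tau_{X,Y}$ is invertible by \eqref{eq:coherence}, so
$h_Z(X\otimes Y)=h_Z(Y\otimes X)$. The same equation shows that
$\rho_\ell(X\otimes Y)$ and $\rho_\ell(Y\otimes X)$ are the composites of two
isomorphisms in the two possible orders. They are therefore conjugate.
\end{proof}

\subsection{The congruences}
We now compare $h_Z$ and $\omega^Z_\ell$ on high tensor powers. It is essential
that the constant $c$ below depends neither on $X$ nor on $j$.

\begin{proposition}\label{prop:congruence}
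Fix $\ell$ and $X_1,\dots,X_r\in\C$. There is an integer $c\geq1$ such that the
following statements hold for every tensor product $X$ of copies of the $X_i$
and every $j\geq c$.
\begin{enumerate}
  \item If $\ell\nmid N$, then
  \[
    h_Z\bigl(X^{\ell^j}\bigr)\equiv\omega^Z_\ell\bigl(X^{\ell^{j-1}}\bigr)
    \pmod{\ell^{j-c}\,\ZZ[\zeta_\ell]}.
  \]
  \item If $Z$ is simple in $\Z(\C)$ and $\ell$ divides the order of $\theta_Z$,
  then $h_Z(X^{\ell^j})$ is divisible by $\ell^{j-c}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\kk_0$ be as in Lemma~\ref{lem:descent}. The Galois group of
$\kk_0(\mu(\kk))$ over $\kk_0$ acts on the roots of unity of $\ell$-power order
through a closed subgroup of $\ZZ_\ell^\times$. This subgroup is infinite,
because a finitely generated field contains only finitely many roots of unity.
Hence it contains $1+\ell^c\ZZ_\ell$ for some $c\geq1$.

Let $\alpha$ run over the eigenvalues of $\rho_{\ell^j}(X)$, and let $S$ be the
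multiset of the numbers $\iota(\alpha_\ell)$. The characteristic polynomial is
defined over $\kk_0$, so $S$ is stable under $\xi\mapsto\xi^u$ for
$u\in1+\ell^c\ZZ_\ell$. If $\xi$ has order $\ell^n$ with $n\geq c$, then its
orbit consists of the products of $\xi$ with the $\ell^{n-c}$-th roots of unity.

(1) Every element of $S$ has order dividing $\ell^j$. By \eqref{eq:powers},
\[
  h_Z\bigl(X^{\ell^j}\bigr)-\omega^Z_\ell\bigl(X^{\ell^{j-1}}\bigr)
  =\sum_{\xi\in S}\bigl(1-\xi^{\ell^{j-1}}\bigr).
\]
Only the elements of order exactly $\ell^j$ contribute. They form orbits of size
$\ell^{j-c}$, and the summand is constant on each orbit since $c\geq1$.

(2) Here $\alpha^{\ell^j}=\theta_Z^{-1}$, so every element of $S$ has order
greater than $\ell^j$. Hence the size of every orbit is divisible by
$\ell^{j-c}$, and so is the size of $S$.
\end{proof}


\section{Cyclotomicity}\label{sec:cyclotomic}

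\subsection{Idempotents}
An idempotent is equal to its $\ell^j$-th power for every $j$. For this reason
the congruences of Proposition~\ref{prop:congruence} become equalities.

\begin{theorem}\label{thm:idempotent}
Let $\C$ be a pivotal finite tensor category and let $Z\in\Z(\C)$. Let
$K=a(\C)$; if $Z$ is projective in $\C$, we also allow $K=\Gr(\C)$. Let
$E\subset\oQ$ be a finite Galois extension of $\QQ$, and let $e\in K\otimes E$
be an idempotent.
\begin{enumerate}
  \item For all but finitely many $\ell$, and for the Frobenius element
  $\varphi\in\Gal(E/\QQ)$ of any prime of $E$ above $\ell$, we have
  \[
    \omega^Z_\ell(e)=\varphi^{-1}\bigl(h_Z(e)\bigr).
  \]
  \item The number $h_Z(e)$ is cyclotomic.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Write $e=\sum_{i=1}^re_i[X_i]$ with $e_i\in E$. We assume that $\ell$ does
not divide $N$, that it is unramified in $E$, and that the $e_i$ are integral at
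all primes above $\ell$. Let $\lambda$ be one of these primes, with local ring
$\cO$ and Frobenius element $\varphi$. The maximal ideal of $\cO$ is $\ell\cO$.
Therefore
\[
  e':=\sum_ie_i^\ell[X_i]\equiv\varphi(e)\pmod{\ell\,(K\otimes\cO)},
\]
where $\varphi$ acts on the coefficients.

For a word $w$ in the letters $1,\dots,r$, let $e_w$ and $X_w$ be the
corresponding product of the $e_i$ and tensor product of the $X_i$. By
Lemma~\ref{lem:additive}, we may apply Lemma~\ref{lem:necklace} with $q=\ell$ to
the maps $h_Z,\omega^Z_\ell:K\otimes\cO\to\cO[\zeta_\ell]$. This gives
\begin{align}
  h_Z(e)=h_Z\bigl(e^{\ell^j}\bigr)
  &=\sum_{i=0}^{j}\ell^i\sum_{w\in\cL_i}e_w^{\ell^{j-i}}\,
    h_Z\bigl(X_w^{\ell^{j-i}}\bigr),\label{eq:expand-h}\\
  \omega^Z_\ell\bigl((e')^{\ell^{j-1}}\bigr)
  &=\sum_{i=0}^{j-1}\ell^i\sum_{w\in\cL_i}e_w^{\ell^{j-i}}\,
    \omega^Z_\ell\bigl(X_w^{\ell^{j-i-1}}\bigr).\label{eq:expand-omega}
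\end{align}
Let $c$ be as in Proposition~\ref{prop:congruence}, let $j>c$, and reduce modulo
$\ell^{j-c}$. The terms with $i\geq j-c$ vanish. The remaining terms of the two
sums agree, by Proposition~\ref{prop:congruence}(1) with $j-i$ in place of $j$.
Since $\varphi(e)$ is an idempotent, Lemma~\ref{lem:necklace}(2) shows that the
left-hand side of \eqref{eq:expand-omega} is congruent to
$\omega^Z_\ell(\varphi(e))$ modulo $\ell^j$. Thus
\[
  h_Z(e)\equiv\omega^Z_\ell(\varphi(e))\pmod{\ell^{j-c}\,\cO[\zeta_\ell]}
\]
for all large $j$, and so the two sides are equal. The idempotent
$\varphi^{-1}(e)$ satisfies the same assumptions as $e$. Substituting it for
$e$, and using that $h_Z$ has integer values on $K$, we obtain (1).

(2) Put $b=h_Z(e)$, and let $\gamma,\eta\in\Gal(E/\QQ)$. By Chebotarev's
theorem, there is a prime $\ell$ as in (1) whose Frobenius elements form the
conjugacy class of $\gamma^{-1}$. Then
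\[
  \gamma(b)=\omega^Z_\ell(e)=\eta\gamma\eta^{-1}(b).
\]
Hence $b$ is fixed by every commutator, so it lies in an abelian extension of
$\QQ$.
\end{proof}

The values of $\omega^Z_\ell$ are algebraic integers. This constrains the
denominator of an idempotent.

\begin{proposition}\label{prop:d-number}
Let $\C$ be a finite tensor category which is pivotal, braided or semisimple.
Suppose that $x\in a(\C)\otimes\oZ$ satisfies
\begin{equation}\label{eq:quasi-idempotent}
  x^2=tx\quad\text{with }t\neq0,\qquad h_\unit(x)=1.
\end{equation}
Then $t$ is a cyclotomic $d$-number.
\end{proposition}
\begin{proof}
First, $t=h_\unit(x^2)$ is an algebraic integer. Suppose that $\C$ is pivotal,
and apply Theorem~\ref{thm:idempotent} to $Z=\unit$ and $e=x/t$. Part (2) shows
that $1/t$ is cyclotomic, and part (1) gives
\begin{equation}\label{eq:unit}
  \omega^\unit_\ell(x)=\frac{t}{\varphi^{-1}(t)}
\end{equation}
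for almost all $\ell$. The left-hand side is in $\oZ$, and every element of the
Galois group occurs as $\varphi$. Thus $t$ is a $d$-number.

In the other two cases, we use Lemma~\ref{lem:cover}. The element
$\rJ(x)\in a(\tC)\otimes\oZ$ satisfies \eqref{eq:quasi-idempotent} with $2t$ in
place of $t$. Hence $2t$ is a cyclotomic $d$-number, and so is $t$.
\end{proof}

In a braided category every object lifts to the center. There are then enough
functions $h_Z$ to determine an idempotent.

\begin{proposition}\label{prop:braided}
Let $\B$ be a braided finite tensor category. Then every idempotent of
$\Gr(\B)\otimes\oQ$, and every idempotent of $a(\B)\otimes\oQ$, has cyclotomic
coefficients in the standard basis.
\end{proposition}
\begin{proof}
Let $e$ be such an idempotent. By Lemma~\ref{lem:cover}, $\frac12\rJ(e)$ is an
idempotent in the corresponding algebra for $\widetilde\B$. Let $V\in\B$, and
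assume that $V$ is projective if we are working with $\Gr(\B)$; in that case
$\rJ(V)$ is projective too. The braiding makes $Z=\rJ(V)$ an object of
$\Z(\widetilde\B)$. By adjunction,
\[
  h_Z\bigl(\tfrac12\rJ(e)\bigr)=\tfrac12h_{U\rJ(V)}(e)=h_V(e),
\]
so $h_V(e)$ is cyclotomic by Theorem~\ref{thm:idempotent}.

For $\Gr(\B)$, the coefficient of $L_i$ is $h_{P_i}(e)$. For $a(\B)$, we use
Auslander's theorem \cite{Aus82} that a finite-dimensional module $X$ over a
finite-dimensional algebra is determined up to isomorphism by the numbers
$h_V(X)$. It says that the functions $h_V$ have no common kernel on $a(\B)$.
Hence each coefficient of $e$ is a rational linear combination of the numbers
$h_V(e)$.
\end{proof}

\subsection{The cyclotomicity theorem and its consequences}
Suppose for a moment that $\C$ is semisimple. Then $\Gr(\C)\otimes\oQ$ is a
semisimple algebra with symmetrizing form $h_\unit$ and dual bases $\{L_i\}$ and
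$\{L_i^*\}$. The \emph{formal codegree} of an irreducible representation $\pi$
is the non-zero scalar $f_\pi$ by which $\sum_i\tr(\pi(L_i))[L_i^*]$ acts in
$\pi$. In terms of matrix coefficients, the Schur orthogonality relations say
that
\begin{equation}\label{eq:schur}
  x_\pi=\sum_i\pi(L_i)_{11}[L_i^*]
\end{equation}
acts in $\pi$ as $f_\pi$ times the matrix unit $E_{11}$, and as zero in the
other irreducible representations. They also show that $\sum_i[L_i][L_i^*]$ acts
in $\pi$ by $f_\pi\dim\pi$; see \cite[\S2]{Ost09}. These facts concern only the
ring $\Gr(\C)$, so they hold for every $p$.

\begin{theorem}\label{thm:main}
Let $\C$ be a finite tensor category over an algebraically closed field of any
characteristic.
\begin{enumerate}
  \item For every $X\in\C$, the number $\FP(X)$ is a cyclotomic integer. The
  number $\FP(\C)$ is a cyclotomic $d$-number.
  \item If $\C$ is braided or semisimple, then every irreducible representation
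  of $\Gr(\C)\otimes\oQ$ is defined over a cyclotomic field.
  \item If $\C$ is semisimple, then its formal codegrees are cyclotomic
  $d$-numbers.
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with the braided case of (2). From it we deduce (1) and the semisimple
case of (2) by passing to the Drinfeld center, as in \cite{ENO05}. Part (3) is
proved last.

If $\C$ is braided, then $\Gr(\C)\otimes\oQ$ is a finite-dimensional commutative
algebra. Its characters are in bijection with its primitive idempotents,
compatibly with the action of $\Gal(\oQ/\QQ)$. By
Proposition~\ref{prop:braided}, an automorphism of $\oQ$ which fixes all roots
of unity fixes these idempotents. Hence it fixes the characters, and their
values on $\Gr(\C)$ are cyclotomic.

Now let $\C$ be arbitrary. Since $\FP$ is a character of $\Gr(\Z(\C))$, the
algebraic integer $\FP(X)=\FP(\rI(X))/\FP(\rI(\unit))$ is cyclotomic; see
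\eqref{eq:center}. By \eqref{eq:regular}, Proposition~\ref{prop:d-number}
applies to the regular element of $\Z(\C)$. It shows that $\FP(\C)^2$ is a
$d$-number. Hence so is the cyclotomic integer $\FP(\C)=\FP(\rI(\unit))$. This
proves (1).

Finally, let $\C$ be semisimple. The underlying object of $\rI(X)$ is
$\bigoplus_iL_i\otimes X\otimes L_i^*$. Thus the image of
$\Gr(\Z(\C))\otimes\QQ$ in $\Gr(\C)\otimes\QQ$ contains $z\sum_i[L_i][L_i^*]$
for every central element $z$. As $\sum_i[L_i][L_i^*]$ is central and
invertible, this image is the whole center. By the braided case, the center is a
product of abelian number fields. Every central simple algebra over a number
field is split by adjoining a root of unity, by the Brauer--Hasse--Noether
theorem. This completes the proof of (2).

For (3), note that $\Gr(\C)$ preserves a finitely generated $\oZ$-lattice in
$\pi$. The lattice is free, since $\oZ$ is a B\'ezout domain. In one of its
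bases, the element $x_\pi$ of \eqref{eq:schur} has coefficients in $\oZ$. It
satisfies $x_\pi^2=f_\pi x_\pi$ and $h_\unit(x_\pi)=\pi(\unit)_{11}=1$, so
Proposition~\ref{prop:d-number} applies.
\end{proof}

\begin{corollary}\label{cor:gap}
If an object $X$ of a finite tensor category satisfies $2<\FP(X)<76/33$, then
$\FP(X)$ is one of
\[
  \frac{\sqrt7+\sqrt3}{2},\qquad \sqrt5,\qquad 1+2\cos\frac{2\pi}{7},\qquad
  \frac{1+\sqrt5}{\sqrt2},\qquad\frac{1+\sqrt{13}}{2}.
\]
\end{corollary}
\begin{proof}
By \cite[Theorem~1.0.5]{CMS11}, these are the only numbers in this interval
which occur as the largest absolute value of the conjugates of a real cyclotomic
integer. The conjugates of $\FP(X)$ are eigenvalues of an integer matrix with
spectral radius $\FP(X)$.
\end{proof}

\subsection{Degrees of subalgebras}
We return to the setting of \cite{SY26}. Let $A$ be a simple commutative algebra
in a braided finite tensor category $\B$. For subalgebras
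$B_1\subseteq B_2\subseteq A$, put $[B_2:B_1]=\FP(B_2)/\FP(B_1)$. The Galois
connection of \cite{SY26} assigns to a subalgebra $B$ a tensor subcategory
$\beta(B)\subseteq\B_A$. If $B_1$ and $B_2$ are closed for this connection, then
$[B_2:B_1]=\FP(\beta(B_1))/\FP(\beta(B_2))$ by \cite[Proposition~4.6]{SY26}.

\begin{corollary}\label{cor:degrees}
The degree $[B_2:B_1]$ is a cyclotomic $d$-number which divides $\FP(\B)$.
\end{corollary}
\begin{proof}
For every subalgebra $B\subseteq A$, the category $\B_B$ is a finite tensor
category and the free module functor $\B\to\B_B$ is surjective
\cite[\S2]{SY26}. Hence $\FP(\B)=\FP(B)\FP(\B_B)$, and the degree is the
dimension of the object $B_2$ of $\B_{B_1}$ \cite[Lemma~6.2.4]{EGNO15}. In
particular, it is an algebraic integer dividing $\FP(\B)$. It equals
$\FP(\B_{B_1})/\FP(\B_{B_2})$, which is a quotient of cyclotomic $d$-numbers.
\end{proof}

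\subsection{Two examples}
The first example shows how Theorem~\ref{thm:idempotent} detects roots of unity
which do not exist in $\kk$.

\begin{example}\label{ex:pointed}
Let $p>0$ and let $\C$ be the category of $\ZZ/p$-graded vector spaces, with
simple objects $\delta_b$. Its global dimension is zero. The simple objects of
$\Z(\C)$ are the $\delta_b$ with the trivial half-braiding, so $N=1$ and all
double braidings between them are trivial. Take $Z=\delta_1$ and
$e=\frac1p\sum_b\zeta_p^{\,b}[\delta_b]$. Then $h_Z(e)=\zeta_p/p$. The number
$\omega^Z_\ell(\delta_b)$ is $1$ if $b\ell\equiv1\pmod p$, and is $0$ otherwise.
So $\omega^Z_\ell(e)$ is obtained from $h_Z(e)$ by the inverse of
$\zeta_p\mapsto\zeta_p^\ell$.
\end{example}

\begin{example}
Consider the commutative fusion ring with basis $1,X,Y$ and
\[
  X^2=1+2Y,\qquad XY=2X+Y,\qquad Y^2=1+X+2Y.
\]
The dimension of $X$ is a root of the irreducible polynomial $t^3-t^2-5t+1$,
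whose discriminant $592$ is not a square. Thus it is not cyclotomic. By
Theorem~\ref{thm:main}, this ring with its basis is not the Grothendieck ring of
a finite tensor category, semisimple or not, in any characteristic.
\end{example}


\section{Cauchy's theorem in positive characteristic}\label{sec:cauchy}
For the rest of the paper, we assume that $p>0$. Since $\FP(\C)$ is a
$d$-number, it lies either in all the prime ideals of $\oZ$ above $\ell$ or in
none of them. The first case occurs exactly when $\ell$ divides its norm. This
section is devoted to the following result.

\begin{theorem}\label{thm:cauchy}
Let $\C$ be a pivotal finite tensor category in characteristic $p>0$, and let
$N=N(\C)$.
\begin{enumerate}
  \item There is an integer $j$ such that $\ZZ[\zeta_{Np^j}]$ contains $\FP(\C)$
  and the dimensions of all objects of $\C$.
  \item A prime $\ell\neq p$ divides the norm of $\FP(\C)$ if and only if it
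  divides $N$.
\end{enumerate}
\end{theorem}

Example~\ref{ex:pointed} shows that $p$ has to be excluded in (2). In the
setting of Corollary~\ref{cor:degrees} with $\B$ pivotal, the theorem implies
that every degree $[B_2:B_1]$ divides a power of $pN(\B)$.

Cauchy's theorem was proved for semisimple complex Hopf algebras by Kashina,
Sommerh\"auser and Zhu \cite{KSZ06}, and was extended to spherical fusion
categories in \cite{NS07b,BNRW16}. We borrow from these works the congruence
between the $\ell$-th indicator and the dimension of the invariants in the
$\ell$-th tensor power. For non-semisimple Hopf algebras, indicators with values
in $\kk$ form linearly recurrent sequences \cite{KMN12}. We need a statement of
this kind for their Brauer lifts. The induction which provides it is modeled on
the Verschiebung filtration of non-commutative Witt vectors
\cite{Hes97,DKNP22}, although we use no result of that theory.

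Our arguments do not settle the following two points.

\begin{question}
Does Theorem~\ref{thm:main}(2) hold when $\C$ is neither braided nor semisimple?
\end{question}

\begin{question}
Does Theorem~\ref{thm:cauchy}(2) hold without a pivotal structure, if $N$ is
replaced by the quasi-exponent of \cite[\S6]{Eti02}?
\end{question}

\subsection{Brauer traces}
For an endomorphism $A$ of an object of $\Vect$, we set
$\Br(A)=\sum_\alpha[\alpha]\in W$, where $\alpha$ runs over the eigenvalues with
their multiplicities. Thus $\nu^Z_m(X)=\Br(\rho_m(X))$. We have
$\Br(AB)=\Br(BA)$, also for rectangular matrices, and $\Br(A^p)=F(\Br(A))$,
where $F$ is the Frobenius automorphism of $W$. The function $\Br$ is not
additive, but its failure to be additive has a universal form.

\begin{lemma}\label{lem:brauer}
For square matrices $A,B$ of the same size over $\kk$ and for $s\geq0$, we have
\[
  F^s\bigl(\Br(A+B)-\Br(A)-\Br(B)\bigr)\equiv
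  \sum_{i=1}^sp^i\sum_{w\in\cL_i}\Br\bigl(w(A,B)^{p^{s-i}}\bigr)\pmod{p^{s+1}W},
\]
where $\cL_i$ is taken for $q=p$ and an alphabet with two letters.
\end{lemma}
\begin{proof}
Let $\widetilde C$ be any matrix over $W$ which lifts a square matrix $C$. We
claim that
\begin{equation}\label{eq:lift}
  \tr\bigl(\widetilde C^{\,p^n}\bigr)\equiv\Br\bigl(C^{p^n}\bigr)\pmod{p^{n+1}W}.
\end{equation}
After conjugating, we may assume that $C$ is triangular. By
Lemma~\ref{lem:necklace}(2), we may then replace $\widetilde C$ by a triangular
lift with Teichm\"uller diagonal entries, for which \eqref{eq:lift} is an
equality.

Now choose lifts of $A$ and $B$, expand
$\tr((\widetilde A+\widetilde B)^{p^s})$ by Lemma~\ref{lem:necklace}(1), and
apply \eqref{eq:lift} to every term.
\end{proof}

Let $\cG$ be a small $\kk$-linear category whose Hom spaces are graded by the
non-negative integers, compatibly with composition. Let $\cK_n$ be the free
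abelian group on the symbols $(g)$, where $g$ is an endomorphism of degree $n$
of some object. Let $H_n$ be the quotient of $\cK_n$ by the elements
\begin{equation}\label{eq:relations}
  (g+g')-(g)-(g'),\qquad (uv)-(vu),
\end{equation}
where $u$ has degree $0$ and $v$ has degree $n$. It is naturally a vector space
over $\kk$. Put $\cK=\bigoplus_{i\geq0}\cK_{p^i}$. A linear functor
$\Psi:\cG\to\Vect$ gives a homomorphism
\[
  \Br_\Psi:\cK\longrightarrow W,\qquad (g)\longmapsto\Br(\Psi(g)).
\]

\begin{lemma}\label{lem:witt}
Let $\Xi$ be a linear endofunctor of $\cG$ which preserves degrees, and let
$N\geq1$. Suppose that $\Delta=\Xi^N-1$ is nilpotent on $H_n$ for each
$n=1,p,p^2,\dots$. Then, for all $x\in\cK$ and $s\geq0$, there is an integer $j$
such that
\[
  \Br_\Psi\bigl(\Xi^{m+Np^j}x\bigr)\equiv\Br_\Psi(\Xi^mx)\pmod{p^sW}
\]
for all $m\geq0$ and all linear functors $\Psi:\cG\to\Vect$.
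\end{lemma}
\begin{proof}
We have $\Br_\Psi(\Xi x)=\Br_{\Psi\circ\Xi}(x)$. Consequently, a linear
congruence which holds for all $\Psi$ remains valid when a polynomial in $\Xi$
with integer coefficients is applied to the arguments. We prove the following
statement by induction on $s$:
\begin{equation}\label{eq:claim}
  \text{for each $x\in\cK$ there is $M$ such that
  $\Br_\Psi(\Delta^Mx)\in p^sW$ for all $\Psi$.}
\end{equation}
This is clear for $s=0$. Assume it for $s$, and let $x\in\cK$. By hypothesis,
some $\Delta^Mx$ is an integer combination of elements \eqref{eq:relations}.
Those of the second kind are killed by $\Br_\Psi$. To those of the first kind we
apply Lemma~\ref{lem:brauer}. If $g$ and $g'$ have degree $n$, then
$w(g,g')^{p^{s-i}}$ has degree $np^s$. We thus obtain an element $y\in\cK$,
independent of $\Psi$, with
\[
  F^s\bigl(\Br_\Psi(\Delta^Mx)\bigr)\equiv p\,\Br_\Psi(y)\pmod{p^{s+1}W}.
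\]
Choose $M'$ as in \eqref{eq:claim} for $y$, and apply $\Delta^{M'}$ to both
arguments. We find $\Br_\Psi(\Delta^{M+M'}x)\in p^{s+1}W$, which completes the
induction.

For large $j$, the polynomial $t^{p^j}-1$ lies in the ideal $(p^s,(t-1)^M)$ of
$\ZZ[t]$. The lemma follows from \eqref{eq:claim} on putting $t=\Xi^N$.
\end{proof}

\subsection{Continuity of the indicators}
Let $\C$ be a pivotal finite tensor category and let $N=N(\C)$. We fix
$Z\in\Z(\C)$ and a projective object $X\in\C$. Our goal is to express the
rotations $\rho_m(X)$ in the form required by Lemma~\ref{lem:witt}.

Let $\cG$ have the same objects as $\C$. A morphism $Y\to Y'$ of degree $a$ is a
morphism $g:Y\otimes X^a\to X^a\otimes Y'$ in $\C$. Its composite with a
morphism $g':Y'\to Y''$ of degree $b$ is
$(\id_{X^a}\otimes g')(g\otimes\id_{X^b})$. Because $X\otimes X^a=X^a\otimes X$,
there is an endofunctor of $\cG$ given by
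\[
  \Xi(Y)=Y\otimes X,\qquad \Xi(g)=g\otimes\id_X .
\]
Let $g_0=\id_X$, regarded as an endomorphism of degree $1$ of the object
$\unit$.

\begin{lemma}\label{lem:Psi}
There is a linear functor $\Psi:\cG\to\Vect$ such that
$\Psi(\Xi^mg_0)=\rho_m(X)$ for all $m\geq1$.
\end{lemma}
\begin{proof}
For $g:Y\to Y'$ of degree $a$, put $V=X^a$ and
\[
  \check g=(g\otimes\id_{V^*})(\id_Y\otimes\coev_V):Y\longrightarrow V\otimes Y'\otimes V^*.
\]
We define $\Psi(Y)=\Hom_\C(Z,Y)$ and
\[
  \Psi(g)(f)=(\id_{Y'}\otimes\ev_V)\circ\tau_{V,Y'\otimes V^*}(\check g\circ f).
\]
Let $g':Y'\to Y''$ have degree $b$, and put $V'=X^b$. The composite of $g$ and
$g'$ corresponds to $(\id_V\otimes\check g'\otimes\id_{V^*})\check g$. By
\eqref{eq:coherence}, rotating $V\otimes V'$ amounts to rotating $V$ and then
$V'$. By naturality of $\tau$, the first rotation commutes with $\check g'$ and
the second one commutes with $\ev_V$. Since
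$\ev_{V\otimes V'}=\ev_{V'}(\id\otimes\ev_V\otimes\id)$, this shows that $\Psi$
preserves composition.

Now $\Xi^mg_0$ is $\id_{X^{m+1}}$, regarded as an endomorphism of degree $1$ of
$X^m$. By naturality of $\tau$,
\[
  \Psi(\Xi^mg_0)(f)=(\id_{X^m}\otimes\ev_X)
  (\id_{X^{m-1}}\otimes\coev_X\otimes\id_X)\circ\tau_{X,X^{m-1}}(f),
\]
and this equals $\rho_m(X)(f)$ by the zigzag identity.
\end{proof}

Up to this point the projectivity of $X$ has not been used. It enters when we
identify the action of $\Xi$ on $H_n$ with a root of the twist.

\begin{lemma}\label{lem:nilpotent}
If $n$ is a power of $p$, including $n=1$, then $\Xi^N-1$ is nilpotent on $H_n$.
\end{lemma}
\begin{proof}
The object $V=X^n$ is projective, and by definition
$H_n=\int^{Y\in\C}\Hom_\C(Y\otimes V,V\otimes Y)$. Consider the coend
\[
  T=\int^{Y\in\C}Y^*\otimes V\otimes Y
\]
with its universal morphisms $i_Y:Y^*\otimes V\otimes Y\to T$. It exists since
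$\C$ is finite. By \cite{DS07,BV12}, it is an object of $\Z(\C)$, whose
half-braiding is determined by
\begin{equation}\label{eq:coend-braiding}
  \sigma_Q\circ(i_Y\otimes\id_Q)=
  (\id_Q\otimes i_{Y\otimes Q})(\coev_Q\otimes\id_{Y^*\otimes V\otimes Y\otimes Q})
  \qquad(Q\in\C).
\end{equation}
The adjoint of $g:Y\otimes V\to V\otimes Y$ is
\[
  \hat g=(\id_{Y^*}\otimes g)(\coev_{Y^*}\otimes\id_V):V\longrightarrow Y^*\otimes V\otimes Y.
\]
The exact functor $\Hom_\C(V,-):\C\to\Vect$ has a right adjoint, so it preserves
the coend $T$. Hence the map
\begin{equation}\label{eq:Hn}
  H_n\longrightarrow\Hom_\C(V,T),\qquad (g)\longmapsto i_Y\circ\hat g
\end{equation}
induces a bijection on linear duals, and is therefore an isomorphism.

We claim that \eqref{eq:Hn} identifies $\Xi^n$ with composition by $\theta'_T$.
For any morphism $f:V\to T$ in $\C$, naturality of $\sigma$ and dinaturality of
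$\ev$ and $\coev$ give
\[
  \theta'_T\circ f=(\ev_V\otimes\id_T)
  \bigl(\id_{V^*}\otimes\sigma_V(f\otimes\id_V)\bigr)(\coev_{V^*}\otimes\id_V).
\]
Substitute $f=i_Y\circ\hat g$. By \eqref{eq:coend-braiding} and the zigzag
identity,
\[
  \theta'_T\circ i_Y\circ\hat g
  =i_{Y\otimes V}\circ(\id_{V^*}\otimes\hat g\otimes\id_V)(\coev_{V^*}\otimes\id_V).
\]
The right-hand side is the image of $\Xi^n(g)=g\otimes\id_V$ under
\eqref{eq:Hn}. This proves the claim.

Since $(\theta'_T)^N$ is unipotent, $\Xi^{nN}-1$ is nilpotent on $H_n$. It
equals $(\Xi^N-1)^n$, because $n$ is a power of the characteristic.
\end{proof}

Lemmas~\ref{lem:witt}, \ref{lem:Psi} and \ref{lem:nilpotent} together prove the
following result.

\begin{proposition}\label{prop:continuity}
Let $X\in\C$ be projective and let $Z\in\Z(\C)$. For every $s\geq0$, there is an
integer $j$ such that
\[
  \nu^Z_m(X)\equiv\nu^Z_{m'}(X)\pmod{p^sW}
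\]
whenever $m,m'\geq1$ and $m\equiv m'\pmod{Np^j}$.\qed
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:cauchy}}
Write $D=\FP(\C)$ and $d_i=\FP(L_i)$. By \eqref{eq:regular}, the element $e=R/D$
is an idempotent with $h_Z(e)=\FP(Z)/D$. Let $E$ be a finite Galois extension of
$\QQ$ containing all the $d_i$. We put $\nu^Z_m(R)=\sum_id_i\,\nu^Z_m(P_i)$ and
$\nu^Z_m(e)=\nu^Z_m(R)/D$.

\begin{proof}[Proof of Theorem~\ref{thm:cauchy}]
(1) Let $Z\in\Z(\C)$ be simple, and set $\xi=\iota(\theta_Z)^{-1}$ and
$b=\FP(Z)/D$. By \eqref{eq:powers}, we have $\nu^Z_1(e)=\xi b$. If
$\ell\equiv1\pmod N$, then each eigenvalue $\alpha$ of $\rho_\ell(P_i)$
satisfies $(\alpha\theta_Z)^\ell=1$, and so $\alpha=\theta_Z^{-1}\alpha_\ell$.
For almost all such $\ell$, Theorem~\ref{thm:idempotent} therefore gives
\[
  \nu^Z_\ell(e)=\xi\,\omega^Z_\ell(e)=\xi\,\varphi^{-1}(b),
\]
where $\varphi$ is a Frobenius element at $\ell$.

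The right-hand side takes only finitely many values. By
Proposition~\ref{prop:continuity}, the left-hand side is as close to $\xi b$ in
the $p$-adic topology as we wish, provided that $\ell\equiv1\pmod{Np^j}$ with
$j$ large. Hence there is an integer $j$ such that the cyclotomic number $b$ is
fixed by the Frobenius elements of almost all primes
$\ell\equiv1\pmod{Np^j}$. By Dirichlet's theorem, $b\in\QQ(\zeta_{Np^j})$.

We may choose the same $j$ for all simple $Z$. The case $Z=\unit$ shows that $D$
lies in this field. So do all $\FP(Z)$, and so does $\FP(X)=\FP(\rI(X))/D$ for
$X\in\C$. These numbers are algebraic integers, which proves (1).

(2) Suppose that $\ell\mid N$. Choose a simple $Z\in\Z(\C)$ such that $\ell$
divides the order of $\theta_Z$. Assume that $\ell$ does not divide the norm of
$D$. Then the coefficients of $e$ lie in the local ring $\cO$ of a prime of $E$
above $\ell$. The expansion \eqref{eq:expand-h} is still valid, since it uses
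only that $h_Z(xy)=h_Z(yx)$, which follows from the invertibility of $\tau$. By
Proposition~\ref{prop:congruence}(2), each of its terms lies in
$\ell^{j-c}\cO$. As $j$ is arbitrary, we get $h_Z(e)=0$. This contradicts
$h_Z(e)=\FP(Z)/D>0$.

Conversely, suppose that $\ell\nmid N$. Take $Z=\unit$. Then
$\rho_m(X)^m=\id$, so $\nu^\unit_{\ell'}(R)=\omega^\unit_{\ell'}(R)$ for every
prime $\ell'\nmid pN$. By Dirichlet's theorem, there are primes
$\ell_j\to\infty$ with $\ell_j\equiv\ell\pmod{Np^j}$.
Proposition~\ref{prop:continuity} shows that $\nu^\unit_{\ell_j}(R)$ converges
$p$-adically to $\nu^\unit_\ell(R)$. By \eqref{eq:unit}, almost all terms of
this sequence belong to the finite set
$\{D/\gamma(D)\mid\gamma\in\Gal(E/\QQ)\}$. Hence so does the limit. Since $D$ is
a $d$-number, we conclude that
\[
  u:=\nu^\unit_\ell(R)\quad\text{is a unit of }\oZ.
\]

Let $\lambda$ be a prime ideal of $\oZ$ above $\ell$. The number
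$\nu^\unit_\ell(P_i)$ is a sum of $h_\unit(P_i^\ell)$ roots of unity of order
dividing $\ell$, so it is congruent to the integer $h_\unit(P_i^\ell)$ modulo
$\lambda$. Using Lemma~\ref{lem:necklace}(1) with $j=1$, and then
\eqref{eq:regular}, we obtain
\[
  u^\ell\equiv\sum_id_i^\ell\,h_\unit(P_i^\ell)\equiv h_\unit(R^\ell)=D^{\ell-1}
  \pmod\lambda .
\]
Thus $D\notin\lambda$ for every such $\lambda$, and $\ell$ does not divide the
norm of $D$.
\end{proof}

\begin{remark}
Apart from \eqref{eq:quasi-idempotent}, the last two paragraphs use only that
$R$ lies in $K_0(\C)\otimes\oZ$. Hence they apply to the elements $x_\pi$ of
\eqref{eq:schur}. It follows that every formal codegree of a pivotal fusion
category in characteristic $p$ divides a power of $pN$, and therefore a power of
$p\,\FP(\C)$.
\end{remark}

We finish with the case of Hopf algebras. The exponent $\exp(H)$ of a
finite-dimensional Hopf algebra $H$ is the order of the Drinfeld element of its
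double $D(H)$, and it is a multiple of the order of every grouplike element of
$H$ \cite[\S2]{EG99}.

\begin{corollary}
Let $H$ be a finite-dimensional Hopf algebra over $\kk$, and suppose that the
square of its antipode is conjugation by a grouplike element $g$. Then a prime
$\ell\neq p$ divides $\dim H$ if and only if it divides $\exp(H)$. In
particular, $\dim H$ is a power of $p$ if and only if $\exp(H)$ is a power of
$p$.
\end{corollary}
\begin{proof}
The category $\C$ of finite-dimensional $H$-modules is pivotal, with
$\FP(\C)=\dim H$. On $\Z(\C)$, which is the category of finite-dimensional
$D(H)$-modules, the twist acts by the product of two commuting elements. One of
them has the order of $g$, and the other has order $\exp(H)$; see
\eqref{eq:drinfeld}. The order of the twist is $N$ times a power of $p$.

If $\ell\mid\dim H$, then $\ell\mid N$ by Theorem~\ref{thm:cauchy}, and hence
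$\ell\mid\exp(H)$. If $\ell\mid\exp(H)$, then $\ell$ divides $N$ or the order of
$g$. It then divides $\dim H$, by Theorem~\ref{thm:cauchy} in the first case and
by the Nichols--Zoeller theorem in the second.
\end{proof}

\end{document}
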